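\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Remark}[Theorem]{Remark}
\def\sign{\operatorname{sign}}
\def\diag{\operatorname{diag}}
\def\OP{\mathrm{OP}}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\K{\mathbb K}
\def\cP{{\cal P}}
\def\cC{{\cal C}}

\begin{document}

\title{Spectral analysis of the modular Hamiltonian of the massive Dirac field on an interval}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\footnotesize
We diagonalize the modular Hamiltonian of an interval for the two-dimensional free Dirac field of arbitrary mass. The eigenfunctions are obtained as convergent series by the Riemann--Hilbert method developed for fractional Gaussian processes. As an application, we show that this operator is a bounded perturbation of the massless one but is never pseudodifferential: its kernel has a singularity $|x+y|^{-1/2}$ on the antidiagonal.
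\end{abstract}

\section{Introduction}

The Tomita--Takesaki theory attaches a one-parameter group to the vacuum state of a quantum field and a region of space-time. Its generator is called the {\it modular Hamiltonian}. It is known for wedges \cite{BW} and, for massless free fields, for double cones \cite{HL}, \cite{CH}. To find it for a {\it massive} free field in a double cone is a long-standing problem, see, e.g., \cite{FG}, \cite{BCM}, \cite{CFM}.

We consider this problem for the Dirac field in two space-time dimensions. Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices, and let
\begin{equation*}
h=-i\sigma_3\,\frac d{dx}+m\sigma_1,\qquad S=\sign(h)
\end{equation*}
in $L_2(\R;\C^2)$. Denote by $S_I$ the compression of $S$ to the interval $I=(-\ell,\ell)$. The modular group of the double cone over $I$ is the second quantization of the group generated by
\begin{equation*}
\K_m=\log\frac{1+S_I}{1-S_I},
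\end{equation*}
see \cite{Ar}, \cite{CH}, \cite{CFM}. Thus, one has to solve the eigenproblem
\begin{equation}\label{problem}
\frac m\pi\int\limits_I\big(i\sigma_3\sign(x-y)K_1(m|x-y|)+\sigma_1K_0(m|x-y|)\big)\psi(y)\,dy=\lambda\psi(x).
\end{equation}
Here $x\in I$, $K_\nu$ is the Macdonald function, and the integral is a principal value. We write $\lambda=\tanh(\pi s)$, so that the corresponding point of the spectrum of $\K_m$ is $2\pi s$. For $m=0$ the answer is the differential operator
\begin{equation*}
\K_0=-2\pi i\sigma_3\sqrt z\,\frac d{dx}\sqrt z,\qquad z=z(x)=\frac{\ell^2-x^2}{2\ell}.
\end{equation*}

Schroer and Wiesbrock \cite{SW} conjectured that for massive free fields the generator is a pseudodifferential operator with the same principal part as in the massless case, see also \cite{Sa}. To our knowledge, the results on $\K_m$ available for $m>0$ are of three kinds. The first order in $m$ was calculated in \cite{ABCH} and \cite{CFM}; it contains a term singular at $y=-x$. The paper \cite{ABCH} also argues that the principal part does not depend on $m$. Numerical studies for massive fields and chains can be found in \cite{ABCH}, \cite{EDTP}, \cite{BCM}. Finally, the R\'enyi entropies were expressed through a Painlev\'e transcendent in \cite{CFH}, using the theory of twist fields \cite{SMJ}, \cite{BL}. None of these results determines the operator, or its singularities, for a fixed positive mass.

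Our approach comes from probability theory. Chigansky and Kleptsyna \cite{ChiKl} applied the Laplace transform to the eigenproblem for the fractional Brownian motion. The absence of singularities of the transform gives a Riemann--Hilbert problem, and then a pair of integral equations on the half-line. These equations are solved by iteration when the frequency is large. Nazarov \cite{Naz} extended this scheme to general boundary conditions by keeping the boundary data as free constants in the equations.

We use this idea with two modifications. First, the matrix symbol in (\ref{problem}) is made scalar by passing to the rapidity variable. Second, we prove that the iterations converge for {\it all} values of the parameters. This gives the spectral resolution of $\K_m$, and then the formula
\begin{equation}\label{answer}
\K_m=2\pi\sqrt z\,(h+mS)\sqrt z+\pi\sqrt{\frac{mz}{\ell}}\ \Big|\frac d{dx}\Big|^{-\frac12}\cP+\dots,
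\end{equation}
where $(\cP\psi)(x)=\sigma_1\psi(-x)$ and the dots stand for terms of order at most $-1$. So, for this field the conjectured principal part is correct, while the conjectured pseudodifferential structure fails for every $m>0$. The scalar field and higher dimensions are not treated here.
\medskip

In Section \ref{Sec2} we solve the problem (\ref{problem}) and prove the expansion theorem. In Section \ref{Sec3} we derive a Painlev\'e equation for the boundary data and a differential system for the eigenfunctions. Section \ref{Sec4} contains the asymptotics as $s\to\infty$. The formula (\ref{answer}) is proved in Section \ref{Sec5}.

\section{Analysis of the problem (\ref{problem}) for arbitrary mass}\label{Sec2}

By scaling, we put $m=1$ until the last theorem. Let $s\in\R$. By an {\it eigenfunction} we mean a solution of (\ref{problem}) belonging to $L_p(I)$ for some $p>1$. Functions on $I$ are extended by zero, and all powers are principal branches.

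\subsection{Reduction to the half-line}\label{reduction}

For $\psi=(\psi_1,\psi_2)$ we put
\begin{equation*}
\widehat\psi(k)=\int e^{kx}\psi(x)\,dx,\qquad k=k(\zeta)=\frac{\zeta+\zeta^{-1}}2,\qquad
Y_\psi(\zeta)=\widehat\psi_1(k)-\frac i\zeta\,\widehat\psi_2(k).
\end{equation*}
Note that $\Re k$ and $\Re\zeta$ have the same sign. The scalar function $Y=Y_\psi$ determines both components:
\begin{equation}\label{inverse}
\widehat\psi_1(k)=\frac{\zeta Y(\zeta)-\zeta^{-1}Y(\zeta^{-1})}{\zeta-\zeta^{-1}},\qquad
\widehat\psi_2(k)=\frac{Y(\zeta)-Y(\zeta^{-1})}{i(\zeta-\zeta^{-1})}.
\end{equation}
One checks that $Y_{h\psi}=\frac i2(\zeta-\zeta^{-1})Y_\psi$. Hence $Y_{S\psi}=-\sign(\Im\zeta)Y_\psi$ on the imaginary axis.

In particular, $\pm1$ are not eigenvalues of $S_I$ in $L_2$, so $\K_m$ is well defined. Indeed, $S$ is unitary, so $S_I\psi=\pm\psi$ implies $S\psi=\pm\psi$. Then the holomorphic function $Y$ vanishes on a half-axis, and $\psi=0$.

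Let $\psi$ be an eigenfunction. The function $(S-\lambda)\psi$ is integrable on $\R$ and vanishes on $I$. Splitting it into the parts on $x<-\ell$ and $x>\ell$, we obtain on the imaginary axis
\begin{equation}\label{main}
i\cosh(\pi s)\Lambda(\zeta)Y(\zeta)=e^{-\ell k}\Phi(\zeta)-e^{\ell k}\Psi(-\zeta),\qquad \Lambda(\zeta)=-\sign(\Im\zeta)-\lambda.
\end{equation}
The functions $\Phi$ and $\Psi$ are holomorphic for $\Re\zeta>0$, continuous up to the boundary except for the origin, and are $O(1+|\zeta|^{-1})$.

The function $Y$ is holomorphic in $\C\setminus\{0\}$, and $|Y|\le C(1+|\zeta|^{-1})e^{\ell|\Re k|}$. Therefore (\ref{main}) extends $\Phi$ and $\Psi$ to $\C\setminus\R_-$, with the same estimate and with one-sided limits on the cut. In terms of $P=\zeta^{\frac12+is}\Phi$ and $Q=\zeta^{\frac12-is}\Psi$, the relation (\ref{main}) becomes
\begin{equation}\label{Y}
Y(\zeta)=e^{-\ell k}(-\zeta)^{-\frac12-is}P(\zeta)+e^{\ell k}\zeta^{-\frac12+is}Q(-\zeta),\qquad \zeta\notin\R.
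\end{equation}
The right-hand side has no jump on $\R\setminus\{0\}$ if and only if, for $\tau>0$,
\begin{equation*}
\aligned
P(-\tau+i0)-P(-\tau-i0)&=2iM(\tau)Q(\tau),\\
Q(-\tau+i0)-Q(-\tau-i0)&=2i\overline M(\tau)P(\tau),
\endaligned
\end{equation*}
where
\begin{equation*}
M(\tau)=\cosh(\pi s)\,\tau^{2is}e^{-\ell(\tau+1/\tau)}.
\end{equation*}

Introduce the Carleman operator
\begin{equation*}
(\cC F)(\zeta)=\frac1\pi\int\limits_0^\infty\frac{F(\tau)}{\tau+\zeta}\,d\tau.
\end{equation*}
The densities $MQ$ and $\overline MP$ extend holomorphically to the sector $|\arg\tau|\le\pi/3$, where they decay faster than any power at $0$ and $\infty$. Rotating the path, we see that their images under $\cC$ are bounded for $|\arg\zeta|\le5\pi/4$. In this sector they have differentiable asymptotic expansions in integer powers of $\zeta$ at $0$ and $\infty$.

By the Sokhotski--Plemelj formula, $P+\cC MQ$ and $Q+\cC\overline MP$ are holomorphic in $\C\setminus\{0\}$. They are $O(|\zeta|^{1/2}+|\zeta|^{-1/2})$ and hence constant. Thus,
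\begin{equation}\label{system}
P+\cC MQ=c_1,\qquad Q+\cC\overline MP=c_2,
\end{equation}
where $c_1=P(\infty)$ and $c_2=Q(\infty)$.

\subsection{Convergence of the iterations}

The unitary substitution $F(\tau)\mapsto e^{\theta/2}F(e^\theta)$ turns the operator $\cC$ in $L_2(\R_+)$ into the Fourier multiplier $1/\cosh(\pi\xi)$. So the operator ${\cal T}=\cC^{1/2}M\cC^{1/2}$ is compact. We claim that
\begin{equation}\label{contraction}
\|{\cal T}\|<1\qquad\text{for all } s\in\R,\ \ell>0.
\end{equation}

We work in the variable $\theta$. A function $v=\cC^{1/2}v_0$ belongs to the Hardy space of the strip $|\Im\theta|<\pi/2$. Its boundary values $v_\pm=v(\cdot\pm i\pi/2)$ satisfy $\|v_+\|^2+\|v_-\|^2=2\|v_0\|^2$. Let also $w=\cC^{1/2}w_0$. Then
\begin{equation*}
({\cal T}v_0,w_0)=\cosh(\pi s)\,J,\qquad J=\int\limits_{\R} e^{-2\ell\cosh\theta+2is\theta}\,v(\theta)\,\overline{w(\bar\theta)}\,d\theta .
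\end{equation*}
Since $|e^{-2\ell\cosh\theta}|\le1$ in the strip, we can shift the path to either boundary line. This gives
\begin{equation}\label{shift}
e^{\pi s}|J|\le\|v_+\|\,\|w_-\|,\qquad e^{-\pi s}|J|\le\|v_-\|\,\|w_+\|.
\end{equation}
The half-sum of these inequalities yields $|({\cal T}v_0,w_0)|\le\|v_0\|\,\|w_0\|$.

Suppose that $\|{\cal T}\|=1$. By compactness, some nonzero $v,w$ turn (\ref{shift}) into equalities. Then the function $e^{-2\ell\cosh\theta+2is\theta}v(\theta)$ is proportional to $w(\theta-i\pi)$ on the line $\Im\theta=\pi/2$. So it extends to a Hardy function in the strip $-\pi/2<\Im\theta<3\pi/2$, and is bounded for $0\le\Im\theta\le\pi$. The harmonic measure of the last strip has density comparable to $1/\cosh\theta$ on $\R$. Hence the logarithmic integral of our function equals $-\infty$, and $v=0$. This contradiction proves (\ref{contraction}).

Consequently, the series
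\begin{equation}\label{series}
\aligned
P&=c_1-\cC Mc_2+\cC M\cC\overline Mc_1-\cC M\cC\overline M\cC Mc_2+\dots,\\
Q&=c_2-\cC\overline Mc_1+\cC\overline M\cC Mc_2-\cC\overline M\cC M\cC\overline Mc_1+\dots
\endaligned
\end{equation}
converge geometrically in $\C+L_2(\R_+)$ and solve (\ref{system}). The solution depends smoothly on $(s,\ell)$. It is unique: if $c_1=c_2=0$, then $v=\cC^{1/2}MQ$ satisfies $v={\cal T}{\cal T}^*v$.

By (\ref{system}), any such solution is holomorphic and bounded for $\Re\zeta>0$. So the asymptotic expansions at $0$ and $\infty$ described above hold for it, and for its derivative in $\ell$.

\subsection{Behavior at the endpoints}

Conversely, take arbitrary $c_1,c_2$ and define $Y$ by (\ref{series}) and (\ref{Y}). Then $Y$ is holomorphic in $\C\setminus\{0\}$, and (\ref{inverse}) defines entire functions of $k$ which are $O(e^{\ell|\Re k|})$. By the Paley--Wiener theorem, they form the transform of a distribution $\psi$ supported in $\overline I$. As $k\to\pm i\infty$,
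\begin{equation*}
\aligned
\widehat\psi_1&=P(\infty)e^{-\ell k}(-2k)^{-\frac12-is}+Q(\infty)e^{\ell k}(2k)^{-\frac12+is}+O(|k|^{-\frac32}),\\
\widehat\psi_2&=-iP(0)e^{-\ell k}(-2k)^{-\frac12+is}+iQ(0)e^{\ell k}(2k)^{-\frac12-is}+O(|k|^{-\frac32}).
\endaligned
\end{equation*}
The remainders are integrable. So, near each endpoint, $\psi$ is a sum of one-sided powers of the distance, with exponents $-\frac12\pm is$, and of a continuous function vanishing outside $I$. In particular, $\psi\in L_p$ for $p<2$.

Further, (\ref{main}) holds, and the components (\ref{inverse}) of $\Phi$ and $\Psi$ are bounded and holomorphic for $\Re k>0$. Hence $(S-\lambda)\psi=0$ in $I$. Thus, the eigenfunctions form a two-dimensional space with coordinates $c_1,c_2$.

By (\ref{inverse}), the inversion formula reads $\psi(x)=\frac1{4\pi i}\int_{-i\infty}^{i\infty}e^{-kx}Y(\zeta)\binom1{-i/\zeta}d\zeta$. For $x\in I$, the Jordan lemma allows us to fold the path onto $\R_+$ in the first term of (\ref{Y}) and onto $\R_-$ in the second one. We obtain
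\begin{equation}\label{eigenfun}
\aligned
\psi(x)=\frac{\cosh(\pi s)}{2\pi}\int\limits_0^\infty\Big(&e^{-(\ell+x)k(\tau)}\tau^{-is}P(\tau)\binom1{-i/\tau}\\
+\,&e^{-(\ell-x)k(\tau)}\tau^{is}Q(\tau)\binom1{i/\tau}\Big)\frac{d\tau}{\sqrt\tau}.
\endaligned
\end{equation}

From now on we also use the variable
\begin{equation*}
u=\log\frac{\ell+x}{\ell-x},\qquad \frac{dx}{du}=z,
\end{equation*}
and identify $L_2(I)$ with $L_2(\R,du)$ by the unitary map $\psi\mapsto\check\psi=\sqrt z\,\psi$. The behavior at the endpoints takes the form
\begin{equation}\label{ends}
\check\psi(u)=\binom{a_\pm e^{isu}}{b_\pm e^{-isu}}+o(e^{-|u|/2}),\qquad u\to\pm\infty,
\end{equation}
where, with $\varkappa=\ell^{is}/(\sqrt2\,\Gamma(\frac12+is))$,
\begin{equation*}
a_-=\varkappa c_1,\qquad a_+=\bar\varkappa c_2,\qquad b_-=-i\bar\varkappa P(0),\qquad b_+=i\varkappa Q(0).
\end{equation*}

Let $N(\zeta)$ be the matrix with rows $(P(\zeta),Q(-\zeta))$ corresponding to $(c_1,c_2)=(1,0)$ and $(0,1)$. It is bounded, has unipotent jumps, and $N(\infty)=1$. Hence $\det N\equiv1$. For every eigenfunction, $(P(0),Q(0))=(c_1,c_2)N_0$, where $N_0=N(0)$.

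The problem (\ref{problem}) is invariant under $\psi\mapsto\overline{\psi(-x)}$ and under $\cP$. These maps send $Y(\zeta)$ to $\overline{Y(-\bar\zeta)}$ and $-i\zeta^{-1}Y(-\zeta^{-1})$, respectively. So they act on $\R_+$ by
\begin{equation}\label{symm}
(P,Q)\mapsto(\overline Q,\overline P),\qquad (P(\tau),Q(\tau))\mapsto(iQ(1/\tau),-iP(1/\tau)).
\end{equation}
Let $(p,q)$ be the first row of $N_0$. By the first symmetry, the second row is $(\bar q,\bar p)$, and so $|p|^2-|q|^2=1$. The second symmetry gives $(q,-p)N_0=(0,-1)$, whence $q$ is real. Therefore,
\begin{equation}\label{N0}
N_0=\begin{pmatrix}e^{i\chi}\cosh\phi&-\sinh\phi\\-\sinh\phi&e^{-i\chi}\cosh\phi\end{pmatrix}=Ge^{-\phi\sigma_1}G,\qquad G=e^{i\chi\sigma_3/2},
\end{equation}
with smooth real functions $\phi(s,\ell)$ and $\chi(s,\ell)$. We fix the branch by requiring $\chi\to0$ as $\ell\to\infty$.

Denote by $\psi_s^\pm$ the eigenfunctions with
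\begin{equation}\label{norm}
(c_1,c_2)=\frac{e^{\pm\phi/2}\,(1,\pm1)\,G^{-1}}{|\varkappa|\sqrt{2\cosh\phi}},\qquad\text{so that}\quad
(P(0),Q(0))=\frac{e^{\mp\phi/2}\,(1,\pm1)\,G}{|\varkappa|\sqrt{2\cosh\phi}},
\end{equation}
and put $\psi_s=\psi_s^+$. The two vectors $(a_+,b_-)$ corresponding to $\psi_s^\pm$ are orthonormal in $\C^2$. Moreover, (\ref{symm}) shows that
\begin{equation}\label{parity}
i\psi_s^-=\cP\psi_s=\sigma_1\overline{\psi_s}.
\end{equation}

\subsection{The eigenfunction expansion}\label{expansion}

Here we use the standard scheme of stationary scattering theory, cf. \cite{Ya}. Write $S_I=S_0+V$, where $S_0$ has the kernel $\frac{i\sigma_3}{\pi(x-y)}$. The kernel of $V$ is $O(1+|\log|x-y||)$. In the variable $u$, the kernel of $S_0$ is $\frac{i\sigma_3}{2\pi\sinh((u-u')/2)}$, that is,
\begin{equation*}
S_0=\sigma_3\tanh(\pi D),\qquad D=-i\,\frac d{du}.
\end{equation*}
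Let ${\cal H}_\pm=L_2(\R,e^{\pm|u|/2}du)$. Then $S_0$ is bounded in ${\cal H}_\pm$, and $V:{\cal H}_-\to{\cal H}_+$ is a Hilbert--Schmidt operator. The space ${\cal H}_-$ is embedded into $L_p(I)$ for $p<4/3$.

For $0<\Im s<1/8$ put $R_0=(S_0-\tanh(\pi s))^{-1}$. On the first component, $R_0$ is the multiplier
\begin{equation*}
\cosh^2(\pi s)\big(\coth(\pi(\xi-s))+\tanh(\pi s)\big).
\end{equation*}
It is the sum of a multiplier bounded and holomorphic for $|\Im\xi|\le\frac12$ and of the operator with the kernel $\frac i\pi\cosh^2(\pi s)e^{is(u-u')}{\bf 1}_{u>u'}$. For the second component one reverses the direction of $u$.

Hence $R_0:{\cal H}_+\to{\cal H}_-$ is norm continuous up to real $s$. For such $s$, the functions $R_0F$ have the form (\ref{ends}) modulo $L_2$, with $a_-=b_+=0$. Similarly, the functions $R_0^*F$ have $a_+=b_-=0$. Also,
\begin{equation*}
\Im(R_0F,F)=\frac{\cosh^2(\pi s)}{2\pi}\sum_{j=1}^2|(F,e_j)|^2,\qquad e_1=\binom{e^{isu}}0,\quad e_2=\binom0{e^{-isu}}.
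\end{equation*}

If $F+VR_0F=0$, then $R_0F$ is an eigenfunction with $c_1=Q(0)=0$. By (\ref{N0}) it vanishes, and so $F=0$. By the Fredholm alternative, the resolvent $R=R_0(1+VR_0)^{-1}$ of $S_I$ is continuous up to real $s$ as an operator from ${\cal H}_+$ to ${\cal H}_-$.

For $F\in{\cal H}_+$ put $F_1=(1+VR_0)^{-1}F$. Since $V$ is symmetric,
\begin{equation*}
\Im(RF,F)=\Im(R_0F_1,F_1)=\frac{\cosh^2(\pi s)}{2\pi}\sum_{j=1}^2|(F,\varphi_j)|^2,\qquad \varphi_j=(1+R_0^*V)^{-1}e_j.
\end{equation*}
The functions $\varphi_j=e_j-R_0^*V\varphi_j$ are the eigenfunctions with $(a_+,b_-)=(1,0)$ and $(0,1)$. So they differ from the pair $\psi_s,\cP\psi_s$ by a unitary matrix. We arrive at the following statement.

\begin{Theorem}\label{diagonal}
Let $\ell>0$, and let $\psi_s$ be given by (\ref{eigenfun}), (\ref{series}) and (\ref{norm}). Then the map
\begin{equation*}
F\mapsto\frac1{\sqrt{2\pi}}\big((F,\psi_s),(F,\cP\psi_s)\big),\qquad F\in C_0^\infty(I),
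\end{equation*}
extends to a unitary operator from $L_2(I;\C^2)$ onto $L_2(\R,ds;\C^2)$. It transforms the modular Hamiltonian into multiplication by $2\pi s$.
\end{Theorem}

Indeed, $d\lambda=\pi\cosh^{-2}(\pi s)\,ds$, and $\pm1$ are not eigenvalues of $S_I$. So the Stone formula shows that the map is an isometry transforming $S_I$ into multiplication by $\tanh(\pi s)$. Its range is therefore invariant under multiplication by bounded functions of $s$. A vector orthogonal to the range is then orthogonal, for almost every $s$, to the values at $s$ of the images of a countable dense set of functions $F$. Since $\psi_s$ and $\cP\psi_s$ are linearly independent, this vector is zero.

\section{Differential equations related to the problem (\ref{problem})}\label{Sec3}

We use the isomonodromy argument going back to \cite{SMJ}. The dot denotes $\ell\,\partial/\partial\ell$.

\subsection{Dependence on the length of the interval}

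Consider the matrix
\begin{equation*}
Z(\zeta)=N(\zeta)\diag\big(e^{-\ell k}(-\zeta)^{-\frac12-is},\ e^{\ell k}\zeta^{-\frac12+is}\big).
\end{equation*}
Across each real half-axis, one of its columns is multiplied by a constant, while the sum of the columns is continuous by (\ref{Y}). So the jump matrices depend neither on $\zeta$ nor on $\ell$. Hence $\zeta Z_\zeta Z^{-1}$ and $\dot ZZ^{-1}$ are holomorphic in $\C\setminus\{0\}$. The expansions of $N$ at $0$ and $\infty$ give
\begin{equation}\label{Lax}
\aligned
\zeta Z_\zeta Z^{-1}&=-\frac{\ell\zeta}2\sigma_3+W-is\sigma_3-\frac12+\frac\ell{2\zeta}\Sigma,\\
\dot ZZ^{-1}&=-\frac{\ell\zeta}2\sigma_3+W-\frac\ell{2\zeta}\Sigma.
\endaligned
\end{equation}
Here $\Sigma=N_0\sigma_3N_0^{-1}$. The matrix $W=-\frac\ell2[N_1,\sigma_3]$ is off-diagonal; $N_1$ is the coefficient of $\zeta^{-1}$ in $N$ at infinity.

We evaluate the sum of the equations (\ref{Lax}) at $\zeta=0$, and take the constant term in their compatibility condition. This yields
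\begin{equation}\label{W}
2W=\dot N_0N_0^{-1}+is(\sigma_3-\Sigma),\qquad \dot W=is[\sigma_3,W]-\frac{\ell^2}2[\sigma_3,\Sigma].
\end{equation}
Put $W_0=G^{-1}WG$ and $\Sigma_0=G^{-1}\Sigma G$. By (\ref{N0}),
\begin{equation*}
\Sigma_0=\cosh(2\phi)\sigma_3+i\sinh(2\phi)\sigma_2,\qquad G^{-1}\dot N_0N_0^{-1}G=\frac{i\dot\chi}2(\sigma_3+\Sigma_0)-\dot\phi\sigma_1.
\end{equation*}
The diagonal and off-diagonal parts of the first relation in (\ref{W}) now read
\begin{equation}\label{W0}
\dot\chi=2s\tanh^2\phi,\qquad W_0=-\frac{\dot\phi}2\,\sigma_1+s\tanh\phi\ \sigma_2.
\end{equation}
The second relation becomes $\dot W_0=is\cosh^{-2}\phi\,[\sigma_3,W_0]-\frac{\ell^2}2[\sigma_3,\Sigma_0]$. Its $\sigma_1$-component is
\begin{equation}\label{Painleve}
\ddot\phi=4\tanh\phi\,\Big(\ell^2\cosh^2\phi-\frac{s^2}{\cosh^2\phi}\Big).
\end{equation}

For $(c_1,c_2)=(1,0)$ we have $\sinh\phi=(\cC\overline MP)(0)$. So (\ref{series}) implies, locally uniformly in $s$,
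\begin{equation}\label{large-l}
\sinh\phi=\frac2\pi\cosh(\pi s)K_{2is}(2\ell)+O(e^{-6\ell}),\qquad \ell\to\infty.
\end{equation}

Next, we show that $\phi>0$. Let $s$ run over a segment containing $0$. By (\ref{large-l}), $\phi>0$ for large $\ell$.

Suppose that $\phi(s,\ell)=0$. Then the eigenfunction with $(c_1,c_2)=(1,0)$ has $a_+=b_+=0$, and thus belongs to $L_2(\R,e^{u/2}du)$. In this space $S_0$ is an isometry, because $|\tanh(\pi(\xi+i/4))|=1$ for real $\xi$. Therefore the norm of $V$ in this space is at least $1-|\lambda|$. On the other hand, its Hilbert--Schmidt norm is $O(\ell|\log\ell|)$ as $\ell\to0$. So $\ell$ cannot be small.

Thus, the zeros of $\phi(s,\cdot)$ lie in a fixed compact subset of $(0,\infty)$. They are simple, by the uniqueness theorem for (\ref{Painleve}). Hence their number does not depend on $s$. For $s=0$ there are none, since all terms of the series for $\sinh\phi$ are positive. We have proved the following result.

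\begin{Theorem}\label{positive}
For every $s\in\R$, the function $\phi(s,\cdot)$ is a smooth positive solution of (\ref{Painleve}) on $(0,\infty)$ with the asymptotics (\ref{large-l}). Moreover, $\chi(s,\ell)=-2s\int_\ell^\infty\tanh^2\phi(s,t)\,\frac{dt}t$.
\end{Theorem}

\begin{Remark}
The equation (\ref{Painleve}) is a form of the fifth Painlev\'e equation. With imaginary $s$, it is known to govern the correlations of twist fields, see \cite{BL}, \cite{CFH}. Here it describes the transmission through the interval: for the eigenfunction with $a_-=1$ and $b_+=0$, formula (\ref{N0}) gives $|a_+|=\tanh\phi$ and $|b_-|=1/\cosh\phi$.
\end{Remark}

\subsection{Dependence on $x$}

By (\ref{Y}) and (\ref{norm}), the transforms $Y_\pm$ of $\psi_s^\pm$ are equal, up to a common factor, to $e^{\pm\phi/2}(1,\pm1)G^{-1}Z\binom11$. So the first equation in (\ref{Lax}) and (\ref{W0}) give
\begin{equation}\label{Yode}
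\Big(\zeta\frac d{d\zeta}+\frac{1+\dot\phi}2\Big)Y_+=\Big(-\frac{\ell\zeta}2e^{\phi}+\frac\ell{2\zeta}e^{-\phi}-\frac{is}{\cosh\phi}\Big)Y_-.
\end{equation}
By the definition of $Y_\psi$, the operators $\zeta\frac d{d\zeta}+\frac12$, $-\frac\zeta2$ and $\frac1{2\zeta}$ correspond to the maps sending $\psi$ to
\begin{equation*}
-ixh\psi-\tfrac12\sigma_3\psi,\qquad \big(\psi_1'+\tfrac i2\psi_2,\ \tfrac i2\psi_1\big),\qquad \big(\tfrac i2\psi_2,\ \tfrac i2\psi_1-\psi_2'\big),
\end{equation*}
respectively. Write $\psi_s=(f,g)$. Then $\psi_s^-=-i(\bar g,\bar f)$ by (\ref{parity}), and (\ref{Yode}) turns into
\begin{equation*}
\aligned
xf'-i\ell e^\phi\bar g'&=\frac{\dot\phi-1}2f+\frac s{\cosh\phi}\,\bar g-ixg-\ell\cosh\phi\ \bar f,\\
xg'-i\ell e^{-\phi}\bar f'&=-\frac{\dot\phi+1}2g-\frac s{\cosh\phi}\,\bar f+ixf+\ell\cosh\phi\ \bar g.
\endaligned
\end{equation*}

We replace $g$ by the unknown $U=xf-i\ell e^\phi\bar g$ and denote
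\begin{equation*}
\mu=\frac{se^{-\phi}}{\ell\cosh\phi},\qquad \alpha=\frac{1+\dot\phi}2-i\mu x,\qquad \gamma=\frac{xe^{-\phi}}\ell,\qquad \beta=\ell\cosh\phi-x\gamma.
\end{equation*}
Solving for the derivatives, we get
\begin{equation*}
\aligned
(\ell^2-x^2)(f'+i\mu f-\gamma\bar f)&=(x+2is\ell)f-\bar\alpha U-\beta\overline U,\\
U'&=i\mu U-\gamma\overline U+\alpha f-\beta\bar f.
\endaligned
\end{equation*}
Finally, put $\check\psi_s=({\sf f},{\sf g})$, ${\sf v}=U/\sqrt{2\ell}$ and $\rho=1/(2\cosh(u/2))$, so that $z=2\ell\rho^2$. Then
\begin{equation}\label{ode}
\aligned
{\sf f}_u&=is{\sf f}+z(-i\mu{\sf f}+\gamma\bar{\sf f})-\rho(\bar\alpha{\sf v}+\beta\bar{\sf v}),\\
{\sf v}_u&=z(i\mu{\sf v}-\gamma\bar{\sf v})+\rho(\alpha{\sf f}-\beta\bar{\sf f}),\\
{\sf g}&=i\gamma\bar{\sf f}-2ie^{-\phi}\rho\,\bar{\sf v}.
\endaligned
\end{equation}

By (\ref{norm}), $a_-(\psi_s^+)=e^\phi a_-(\psi_s^-)$. So the singular terms in $U$ cancel at $x=-\ell$, and (\ref{ends}) gives
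\begin{equation}\label{data}
\lim_{u\to-\infty}{\sf v}=0,\qquad \lim_{u\to\pm\infty}e^{-isu}{\sf f}=a_\pm,\qquad a_+=\bar a_-,\qquad |a_-|^2=\frac1{1+e^{-2\phi}}.
\end{equation}

\section{Large values of the spectral parameter}\label{Sec4}

In this section $s\to+\infty$.

\subsection{Asymptotics of $\phi$}

We regard $\phi$ as a function of $y=\log\ell$. All estimates are locally uniform in $y$.

Fix $y_0$. Since $\phi>0$, the quotient $\phi(y)/\cos(y-y_0)$ attains its minimum on $|y-y_0|<\pi/2$ at some point $y_1$. We have $\phi(y_0)\ge\phi(y_1)$ and $\ddot\phi(y_1)\ge-\phi(y_1)$. By (\ref{Painleve}) and the inequality $\phi\coth\phi\le\cosh^2\phi$, at the point $y_1$
\begin{equation*}
s^2\le(\ell^2+1)\cosh^4\phi.
\end{equation*}
Hence $e^{2\phi(y_0)}\ge cs$ with $c>0$.

With this bound, (\ref{Painleve}) implies $\ddot\phi\ge ce^{2\phi}-Cs$. At the maximum point of $\phi(y)+\log\cos(y-y_0)$ we have $\ddot\phi\le\cos^{-2}(y-y_0)$, and thus $e^{2\phi}\cos^2(y-y_0)\le Cs$. Hence $e^{2\phi(y_0)}\le Cs$.

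So the function $\eta=\phi-\frac12\log(4s/\ell)$ is bounded. It satisfies
\begin{equation*}
\ddot\eta=s\,{\cal N}(\ell,\eta,s^{-1}),\qquad {\cal N}(\ell,\eta,0)=8\ell\sinh(2\eta),
\end{equation*}
where ${\cal N}$ is analytic for small $s^{-1}$. Since ${\cal N}_\eta(\ell,0,0)\ne0$, this equation has a formal solution $\sum_{j\ge1}\eta_j(\ell)s^{-j}$. Let $\delta$ be the difference between $\eta$ and the $n$-th partial sum. By the mean value theorem,
\begin{equation*}
\ddot\delta=s\,b(y,s)\,\delta+O(s^{-n}),\qquad 0<c\le b\le C.
\end{equation*}
The maximum principle on the segment $|y-y_0|\le1$ gives
\begin{equation*}
|\delta|\le Cs^{-n-1}+C\,\frac{\cosh(\sqrt{cs}\,(y-y_0))}{\cosh\sqrt{cs}}.
\end{equation*}
Therefore $\delta$ and $\ddot\delta$, and hence $\dot\delta$, are $O(s^{-n})$ for $|y-y_0|\le\frac12$. Thus, $\eta$ and $\dot\eta$ have complete asymptotic expansions in powers of $s^{-1}$.

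\subsection{Asymptotics of the eigenfunctions}

Now $\ell$ is fixed. We write $[s^{-r}]$ for any function having an asymptotic expansion $\sum_{j\ge0}d_j(u)s^{-r-j}$ in the space of functions of $u\in\R$ bounded with all derivatives. No smoothness in $s$ is required. By the previous subsection,
\begin{equation*}
\gathered
e^{-\phi}=\tfrac12\sqrt{\ell/s}+[s^{-\frac32}],\qquad \mu=\tfrac12+[s^{-1}],\qquad \alpha=[1],\\
\beta=\sqrt{\ell s}+[s^{-\frac12}],\qquad \gamma=[s^{-\frac12}].
\endgathered
\end{equation*}
For $\Xi=({\sf f},{\sf v},\bar{\sf f},\bar{\sf v})^\top$, the system (\ref{ode}) reads
\begin{equation}\label{Xi}
\Xi_u=(is{\sf J}+\Omega)\Xi,\qquad {\sf J}=\diag(1,0,-1,0),\qquad \Omega\sim\sum_{j\ge-1}s^{-j/2}\Omega_j(u),
\end{equation}
and the expansion of $\Omega$ holds in the Schwartz class.

The matrix $\Omega_{-1}$ has nonzero entries only in the positions $(1,4)$, $(2,3)$, $(3,2)$, $(4,1)$. So there is a Schwartz matrix $T(u)$ with $i[{\sf J},T]+\Omega_{-1}=0$. The substitution $\Xi=(1+s^{-1/2}T)\widetilde\Xi$ replaces $\Omega$ by a matrix bounded in $L_1(\R)$ uniformly in $s$. By the Gronwall lemma, the propagator of (\ref{Xi}) is bounded on the whole line, uniformly in $s$.

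We look for a formal solution $e^{isu}{\sf A}\,{\bf n}$ with a scalar ${\sf A}$ and ${\bf n}=(1,n_2,n_3,n_4)^\top$. The equations are
\begin{equation*}
{\sf A}_u={\sf A}\,(\Omega{\bf n})_1,\qquad is(1-{\sf J}_{jj})n_j=(\Omega{\bf n})_j-n_j(\Omega{\bf n})_1-(n_j)_u,\quad j=2,3,4.
\end{equation*}
They determine $n_j$ recursively as series in positive powers of $s^{-1/2}$ with Schwartz coefficients. The system is invariant under changing the signs of $s^{1/2}$ and of the last two components. Hence $n_2$ and $(\Omega{\bf n})_1$ contain only integer powers of $s$, while $n_3$ and $n_4$ contain only half-integer ones. The first terms are
\begin{equation*}
\gathered
n_2=\frac{\rho\alpha}{is}+[s^{-2}],\qquad n_4=-\frac{\rho\beta}{is}+[s^{-\frac32}],\\
n_3=\frac{z\gamma-\rho(\alpha n_4+\beta n_2)}{2is}+[s^{-\frac52}]=\frac{z\gamma}{2is}+[s^{-\frac52}],\\
(\Omega{\bf n})_1=-i\mu z-\rho\beta n_4+[s^{-1}]=-iz+[s^{-1}].
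\endgathered
\end{equation*}
With the normalization ${\sf A}(-\infty)=e^{i\ell}$ we get ${\sf A}=e^{-ix}(1+[s^{-1}])$. A second formal solution is obtained by complex conjugation and interchanging the two pairs of components.

Sufficiently long partial sums satisfy (\ref{Xi}) with an error $O(s^{-n})$ in $L_1(\R)$, for any given $n$. We match the data (\ref{data}) at $-\infty$ and use the bound for the propagator. This gives
\begin{equation*}
{\sf f}=\mathfrak e+\bar n_3\bar{\mathfrak e},\qquad \bar{\sf v}=n_4\mathfrak e+\bar n_2\bar{\mathfrak e},\qquad\text{where}\quad \mathfrak e=\kappa\,e^{isu}{\sf A},\quad \kappa=a_-e^{-i\ell},
\end{equation*}
up to any power of $s^{-1}$, uniformly in $u$. By (\ref{Xi}), the same holds for all derivatives in $u$.

It remains to find $\kappa$. Letting $u\to+\infty$ and using $a_+=\bar a_-$, we get $\bar\kappa=\kappa(1+[s^{-1}])$. Since $|\kappa|^2=1+[s^{-1}]$, it follows that $\pm\kappa=1+[s^{-1}]$. Substitution into the last line of (\ref{ode}) completes the proof of the following theorem.

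\begin{Theorem}\label{WKB}
Let $\ell>0$. As $s\to+\infty$, we have $\cosh^2\phi=s/\ell+[1]$ and, up to a sign,
\begin{equation*}
\check\psi_s=\mathfrak e\begin{pmatrix}1\\ \dfrac z{2s}+[s^{-2}]\end{pmatrix}+\bar{\mathfrak e}\begin{pmatrix}\dfrac{i\gamma z}{2s}+[s^{-\frac52}]\\ i\gamma+[s^{-\frac32}]\end{pmatrix},\qquad \mathfrak e=e^{isu-ix}\big(1+[s^{-1}]\big),
\end{equation*}
where $\gamma=xe^{-\phi}/\ell$.
\end{Theorem}

\section{Application to the singularities of the modular Hamiltonian}\label{Sec5}

Let $E_\pm$ be the spectral projections of $\K=\K_1$ corresponding to $\R_\pm$. Put $L=\sqrt z\,h\sqrt z$. In the variable $u$ we have $L=\sigma_3D+z\sigma_1$.

The operator $\cP$ commutes with $L$ and $z$. The matrix $\sigma_2$ anticommutes with $S_I$, $\K$, $L$ and $\cP$. In particular, $E_-=\sigma_2E_+\sigma_2$, so it suffices to consider $s>0$. By Theorem \ref{WKB}, $(F,\psi_s)$ decays faster than any power of $s$ for $F\in C_0^\infty(I)$. Hence such $F$ belong to the domain of $\K$.

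Define $r_s$ by the relation
\begin{equation}\label{residual}
(s-L)\check\psi_s=z\check\psi_s+\frac{ze^{-\phi}}\ell\,\cP\check\psi_s+r_s.
\end{equation}
We substitute the expansion of Theorem \ref{WKB} and use (\ref{parity}) together with
\begin{equation*}
D\mathfrak e=(s-z+[s^{-1}])\mathfrak e,\qquad D\bar{\mathfrak e}=-(s-z+[s^{-1}])\bar{\mathfrak e},\qquad D(i\gamma)=\frac{ze^{-\phi}}\ell.
\end{equation*}
All terms of orders $s^0$ and $s^{-1/2}$ cancel. Up to the same sign as in Theorem \ref{WKB},
\begin{equation}\label{r}
r_s=[s^{-1}]e^{isu}+[s^{-\frac32}]e^{-isu}.
\end{equation}

{\bf 1. Boundedness.} By (\ref{data}) and the Gronwall lemma, $\Xi$ is bounded uniformly in $u$ and $s\ge0$. So (\ref{ode}) gives $|r_s|\le C(1+s)\rho(u)$. Combining this with (\ref{r}), we obtain $\int|r_s|^2du=O(s^{-2}\log s)$ for large $s$. Thus, $r_s(u)$ is square integrable over $s>0$, $u\in\R$.

Let $F\in C_0^\infty(I)$. Under the map of Theorem \ref{diagonal}, the first component of the image of $(\frac1{2\pi}\K-L)F$ is $(2\pi)^{-1/2}$ times
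\begin{equation*}
(F,(s-L)\psi_s)=(zF,\psi_s)+\frac{e^{-\phi}}\ell(zF,\cP\psi_s)+(\check F,r_s).
\end{equation*}
Its norm in $L_2(\R_+,ds)$ is at most $C\|F\|$. The second component is obtained by replacing $F$ with $\cP F$. Using $\sigma_2$ for $s<0$, we conclude that $\K-2\pi L$ is bounded on $C_0^\infty(I)$. This set is a core for $\K_0=2\pi\sigma_3D$, and $\K$ is self-adjoint. Therefore $\K$ is a bounded perturbation of $\K_0$.
\medskip

{\bf 2. The kernel.} Denote by $\OP^r$ the class of classical matrix pseudodifferential operators of order $r$ on $I$, including all operators with smooth kernels. This class is the same in the variables $x$ and $u$. Consider a kernel
\begin{equation*}
\frac1{2\pi}\int\limits_1^\infty e^{\pm is(u-u')}d(u,u',s)\,ds,\qquad d\sim\sum_{j\ge0}d_j(u,u')s^{r-j},
\end{equation*}
where the expansion holds with all derivatives in $u,u'$. Replacing $d$ by a classical symbol with the same expansion changes the kernel by a smooth function. So it defines an operator in $\OP^r$, with the principal symbol $d_0(u,u)|\xi|^r{\bf 1}_{\pm\xi>0}$. With the phase $\pm s(u+u')$ we get an operator in $\OP^r\cP$.

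Let ${\cal D}_s$ be the spectral density from Theorem \ref{diagonal},
\begin{equation*}
{\cal D}_sF=\frac1{2\pi}\big((F,\psi_s)\psi_s+(F,\cP\psi_s)\cP\psi_s\big).
\end{equation*}
It commutes with $\cP$. By (\ref{eigenfun}), bounded sets of $s$ contribute only smooth kernels. By Theorem \ref{WKB}, the kernel of ${\cal D}_s$ contains the phases $\pm s(u-u')$ with amplitudes of order $0$, and the phases $\pm s(u+u')$ with amplitudes of order $-\frac12$. In particular,
\begin{equation*}
\int\limits_0^\infty\frac{e^{-\phi}}\ell\,{\cal D}_s\,ds\in B_++\OP^{-1}\cP,
\end{equation*}
where $B_+\in\OP^{-\frac12}$ has the principal symbol $(1+\sigma_3\sign\xi)/(4\sqrt{\ell|\xi|})$.

Now we integrate $(s-L){\cal D}_s$ over $s>0$. By (\ref{residual}) and (\ref{r}),
\begin{equation*}
\Big(\frac{\K}{2\pi}-L\Big)E_+\in zE_++zB_+\cP+\OP^{-1}+\OP^{-\frac32}\cP.
\end{equation*}
We conjugate this relation by $\sigma_2$ and subtract the result from it:
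\begin{equation*}
\frac{\K}{2\pi}-L\in z(E_+-E_-)+z(B_++\sigma_2B_+\sigma_2)\cP+\OP^{-1}+\OP^{-\frac32}\cP.
\end{equation*}
The operator $E_+-E_--S_I$ has a smooth kernel, since $\sign s-\tanh(\pi s)$ decays exponentially. Also, $zS_I-\sqrt z\,S_I\sqrt z\in\OP^{-1}$. Finally, the principal symbol of $B_++\sigma_2B_+\sigma_2$ is $1/(2\sqrt{\ell|\xi|})$, and $\xi=zp$, where $p$ is the variable dual to $x$. Restoring the mass, we obtain our main result.

\begin{Theorem}\label{structure}
Let $m>0$ and $\ell>0$.

1. The operators $\K_m$ and $\K_0$ have the same domain, and $\K_m-\K_0$ is bounded in $L_2(I;\C^2)$.

2. On $C_0^\infty(I)$ we have
\begin{equation*}
\K_m=2\pi\sqrt z\,(h+mS_I)\sqrt z+A+B\cP,
\end{equation*}
where $A\in\OP^{-1}$, and $B\in\OP^{-\frac12}$ is elliptic with the scalar principal symbol $\pi\sqrt{mz(x)/(\ell|p|)}$.

3. The kernel of $\K_m$ is smooth for $y\ne\pm x$. Near any point $(x_0,-x_0)$ with $0<|x_0|<\ell$, it is the sum of a continuous function and
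\begin{equation*}
\frac{\sqrt{\pi m(\ell^2-x^2)}}{2\ell}\ \frac{\sigma_1}{\sqrt{|x+y|}}.
\end{equation*}
In particular, $\K_m$ is not a pseudodifferential operator.
\end{Theorem}

The last item follows from the second one. Indeed, the multiplier $|p|^{-1/2}$ has the kernel $(2\pi|x-y|)^{-1/2}$, and operators in $\OP^{-\frac32}$ have continuous kernels. The kernel of a pseudodifferential operator, on the other hand, is smooth off the diagonal.

\begin{Remark}
1. The principal symbol of $\K_m$ does not depend on the mass, as predicted in \cite{SW} and \cite{ABCH}. However, the term of order zero is already nonlocal: it contains the kernel $2imz(x)\sigma_3/(x-y)$.

2. The first-order formula of \cite{ABCH}, \cite{CFM} has singularities of the types $\delta(x+y)$ and $|x+y|^{-1}$. By Theorem \ref{structure}, neither is present for a fixed $m>0$, and the actual singularity is proportional to $\sqrt m$. Thus, the limits of small mass and of high frequency do not commute.
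\end{Remark}

\end{document}
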